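\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}

\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\EE{\mathbb{E}}
\def\LL{\mathcal{L}}
\def\NN{\mathcal{N}}
\def\eps{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{property}{Property}

\begin{document}

\title{A necessary and sufficient Osgood condition for\\ Hamiltonian flows with rough force terms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that Newton's equation has a unique measure preserving flow, in any dimension, for a bounded force whose $L^2$ modulus of continuity is $\omega(r)/\sqrt r$ with $\omega$ an Osgood modulus. For every other concave $\omega$, we construct a potential in the plane whose gradient has this modulus, even in $L^\infty$, and which has no such flow. The exact condition is also obtained in each $L^p$, $1\le p\le\infty$.
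\end{abstract}

\section{Introduction}

We consider the motion of a particle in $\RR^d$ subject to a given force $F$,
\begin{equation}\label{newton}
\begin{cases}
\partial_tX(t,x,v)=V(t,x,v), & X(0,x,v)=x,\\
\partial_tV(t,x,v)=F(t,X(t,x,v)),\quad & V(0,x,v)=v,
\end{cases}
\end{equation}
together with the associated Liouville equation
\begin{equation}\label{liouville}
\partial_tf+v\cdot\nabla_xf+F\cdot\nabla_vf=0 .
\end{equation}
A measurable map $Z=(X,V)$ is a \emph{regular flow} on $[0,T]$ if $Z(\cdot,x,v)$ is an absolutely continuous solution of \eqref{newton} for almost every $(x,v)$, and if the image of Lebesgue measure under $Z(t,\cdot)$ has a density which is bounded uniformly in $t$. The flow of a smooth bounded force is regular, and it enjoys the stronger

\begin{property}\label{P}
For each $t\in\RR$, the map $Z(t,\cdot)$ preserves Lebesgue measure and is invertible up to null sets. If $F$ does not depend on time, then $Z(t+s,\cdot)=Z(s,Z(t,\cdot))$ almost everywhere, for all $s,t\in\RR$.
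\end{property}

Champagnat and Jabin \cite{CJ} proved that there is a unique flow with this property when $F=F(x)$ belongs to $H^{3/4}\cap L^\infty$, and they left the optimal assumption open. Our purpose is to identify it in terms of moduli of continuity.

A \emph{modulus} is a continuous, increasing and concave function $\omega$ on $[0,\infty)$ with $\omega(0)=0$. Given $1\le p\le\infty$, set
\[
\nu=\min\{1/2,\;1-1/p\}.
\]
We consider forces $F\in L^p_{loc}(\RR\times\RR^d)$ such that, for each compact set $\mathcal K\subset\RR\times\RR^d$ and $0<|h|\le1$,
\begin{equation}\label{H}
\|F(t,x+h)+F(t,x-h)-2F(t,x)\|_{L^p(\mathcal K)}\le C_{\mathcal K}\,\frac{\omega(|h|)}{|h|^{\nu}} .
\end{equation}
The same bound on first differences of course implies \eqref{H}.

\begin{thm}\label{main}
Let $d\ge1$ and $1\le p\le\infty$. Assume \eqref{H} with a modulus satisfying Osgood's condition
\begin{equation}\label{osgood}
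\int_0^1\frac{dr}{\omega(r)}=\infty .
\end{equation}
\begin{itemize}
\item[(i)] On any interval $[0,T]$, Eq.~\eqref{newton} has at most one regular flow, and Eq.~\eqref{liouville} has at most one nonnegative, bounded, compactly supported solution with given initial datum.
\item[(ii)] Suppose also that $F\in L^\infty$, or that $F=-\nabla\phi(x)$ with $\phi$ bounded from below. Then a regular flow exists for all times and satisfies Property~\ref{P}.
\item[(iii)] The flow in (ii) is the limit, locally in measure and locally uniformly in time, of the flows of any smooth forces $F^j\to F$ in $L^1_{loc}$ which are uniformly bounded, or which derive from potentials $\phi^j\to\phi$ in $L^1_{loc}$ that are uniformly bounded from below.
\end{itemize}
\end{thm}

Condition \eqref{osgood} is necessary for every $p$, already for autonomous Hamiltonian systems.

\begin{thm}\label{sharp}
Let $d\ge2$, $1\le p\le\infty$, and let $\omega$ be any modulus for which \eqref{osgood} fails. There is a continuous, compactly supported $\phi$ on $\RR^d$ such that $F=-\nabla\phi$ satisfies \eqref{H} and Eq.~\eqref{newton} has no regular flow on any interval $[0,T]$, $T>0$. Moreover Eq.~\eqref{liouville} has two different nonnegative, bounded, compactly supported solutions on $[0,3]$ with the same initial datum. If $p\ge2$, the force is continuous and
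\[
|F(x+h)-F(x)|\le C\,\omega(|h|)/\sqrt{|h|}\qquad\mbox{for all $x$ and }0<|h|\le1 .
\]
\end{thm}

For $p=2$ and $\omega(r)=r$, assumption \eqref{H} describes locally the Besov space $B^{1/2}_{2,\infty}$. This space contains $H^{3/4}$, but also $H^{1/2}$, $C^{1/2}$ and $BV\cap L^\infty$. Th.~\ref{main} reaches below half a derivative as well: for every $p\ge2$, an $L^p$ modulus of continuity
\[
\sqrt r\,\big(\log(1/r)\big)^\beta
\]
guarantees well-posedness in dimension $d\ge2$ exactly when $\beta\le1$. For $p=1$ and $\omega(r)=r$ one gets $B^1_{1,\infty}\supset BV$. Thus one statement covers both $BV$ and $H^{3/4}$, two assumptions which cannot be compared, as noted in \cite{CJ}.

The theory of flows defined almost everywhere goes back to DiPerna and Lions \cite{DL} for Sobolev vector fields and to Ambrosio \cite{Am} for $BV$ fields. Crippa and De Lellis \cite{CD} gave a quantitative version based on maximal functions. Sobolev and Osgood conditions were combined by Li and Luo \cite{LL} and by De Philippis and Franchi \cite{DF}. For general divergence free fields one cannot go much below one derivative, see Jabin \cite{Ja}. R.~Colombo and Kumar \cite{CK} showed that uniqueness of integrable solutions of the continuity equation can fail for every non Osgood modulus.

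More is known for \eqref{newton}. Bouchut \cite{Bo} treated $BV$ forces, and Bohun, Bouchut and Crippa \cite{BBC} treated forces whose gradient is a singular integral of a measure. The pointwise Osgood condition can be relaxed by a logarithmic factor for second order equations, see \cite{CISS}. When $d=1$ and $F=F(x)$, conservation of energy makes any differentiability unnecessary \cite{BD,Ha}, which explains the restriction $d\ge2$ in Th.~\ref{sharp}. Jabin and Masmoudi \cite{JM} developed the approach of \cite{CJ} for relativistic particles, using the wave equation satisfied by the field. We know of no published improvement of the exponent $3/4$ for general forces in dimension $d\ge2$. A threshold at half a derivative does appear in two related places. The one dimensional example of \cite[Section 3]{CJ} shows that their quantitative estimate fails below it, although the flow remains unique there. And M.~Colombo, Hess-Childs and Rowan \cite{CHR} found the threshold $1/2$ for first order equations with random H\"older fields.

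As in \cite{CJ}, our gain comes from integrating the force along trajectories; see also \cite{CG} for this point of view. We borrow from \cite{Bo,BBC} a distance which weighs $x$ and $v$ differently, and from \cite{CD} the use of maximal functions. The new ingredient is an induction on the length of the time interval. If a set of trajectories is close to free motion, in a Lipschitz sense, on all the smaller dyadic intervals, then the gain of half a derivative given by the averaging lemma of \cite{GLPS} holds on this set with no loss at all. This in turn shows that most of these trajectories are close to free motion on the larger interval. The averaging estimate rests on a monotonicity property of a Fourier multiplier, in the spirit of the energy methods of \cite{AL,JLT}.

Section~\ref{prelim} states the estimate on the distance between trajectories and deduces Th.~\ref{main} from it. Section~\ref{example} contains the proof of Th.~\ref{sharp}, and Section~\ref{control} the proof of the estimate. These last two sections are independent.

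\paragraph{Notation}
\begin{itemize}
\item $\LL$ is Lebesgue measure and $W_\#\mu$ is the image of $\mu$ under $W$. Absolutely continuous measures are identified with their densities.
\item A dyadic interval is an interval $[k2^{-i},(k+1)2^{-i}]\subset[0,1]$.
\item The spectrum of $g(t,x)$ is the support of its Fourier transform in $x$.
\item $\rho$ is a real even Schwartz function on $\RR^d$ such that convolution with $\rho$ is a multiplier equal to $1$ on $B(0,1)$ and to $0$ outside $B(0,2)$. We put $\rho_j=2^{jd}\rho(2^j\cdot)$.
\item The value of the constant $C$ is allowed to vary.
\end{itemize}

\section{Preliminary results}\label{prelim}

\subsection{Reduction to an estimate on families of curves}

Assumption \eqref{H} is stable under affine changes of time, so we work on $[0,1]$. Fix $R>0$. A \emph{family of curves} consists of a measure space $(\Omega,\mu)$ and a jointly measurable map $(t,a)\mapsto Z_t(a)=(X_t(a),V_t(a))\in\RR^{2d}$, absolutely continuous in $t\in[0,1]$, such that
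\begin{equation}\label{family}
\dot X_t=V_t,\qquad |Z_t|\le R,\qquad (Z_t)_\#\mu\le\LL .
\end{equation}
In particular $\mu(\Omega)\le C$ and $(X_t)_\#\mu\le C\LL$, with $C=C(d,R)$. Different curves may start from the same point. Thus two families indexed by $\Omega$ can be merged into one, indexed by two copies of $(\Omega,\mu/2)$.

For two labels $a,b\in\Omega$ and parameters $\tau,\delta>0$, we write
\[
\xi_t=X_t(a)-X_t(b),\qquad \eta_t=V_t(a)-V_t(b),\qquad D_\tau(t)=\frac{|\xi_t|}{\tau}+|\eta_t|+\delta .
\]
The main estimate is the following.

\begin{prop}\label{key}
There are $c_0=c_0(d)\in(0,1)$ and $C=C(d,R)$ with the following property. Let $1\le p\le2$ and $G=\sum_{j=0}^nG_j$, where $G_j\in L^p([0,1]\times\RR^d)$ has spectrum in $B(0,2^{j+1})$. Let $\delta>0$ and consider a family of curves which all satisfy
\begin{equation}\label{defect}
\int_0^1|\dot V_t-G(t,X_t)|\,dt\le c_0\,\delta\,2^{-n/4}.
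\end{equation}
Then for each $\tau=2^{-i}\le1$ there is a function $\NN:\Omega\to[0,\infty]$ with
\[
\int_\Omega\NN\,d\mu\le C\tau^p\sum_{j=0}^n2^j\|G_j\|_{L^p}^p
\]
such that, for all $a,b\in\Omega$ and all $s\le t$ in $\tau\ZZ\cap[0,1]$,
\[
D_\tau(t)\le3^{(t-s)/\tau}\;6^{\NN(a)+\NN(b)}\,D_\tau(s).
\]
\end{prop}

\subsection{From Prop.~\ref{key} to Th.~\ref{main}}

Osgood's condition is used only in the next statement.

\begin{prop}\label{stab}
Assume \eqref{H} and \eqref{osgood}. For all $R,\eps>0$ there is $\gamma>0$ such that, for any family of curves satisfying $\int_0^1|\dot V_t-F(t,X_t)|\,dt\le\gamma$, there is a set $E$ with $\mu(E)\le\eps$ for which
\[
a,b\notin E,\quad|Z_0(a)-Z_0(b)|\le\gamma\qquad\Longrightarrow\qquad\sup_{0\le t\le1}|\xi_t|\le\eps .
\]
\end{prop}

\begin{proof}
As \eqref{H} is local, we may assume $p\le2$, so that $\nu=1-1/p$. Multiplying $F$ by a smooth cutoff equal to $1$ on $B(0,R)$ adds at most $C|h|\le C\omega(|h|)$ to the left side of \eqref{H}. So we may assume that \eqref{H} holds in $L^p([0,1]\times\RR^d)$. Set
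\[
\alpha_n=\max\{n,\;2^n\omega(2^{-n})\},
\]
which is nondecreasing by concavity. Since $\rho$ is even, $\rho_n*F-F$ is half the integral of the second differences of $F$ against $\rho_n(h)$. Together with $\omega(|h|)\le(1+2^n|h|)\,\omega(2^{-n})$, this gives
\[
\|F-\rho_n*F\|_{L^p}\le C2^{-n/p}\alpha_n .
\]
Hence $G_0=\rho_0*F$ and $G_j=(\rho_j-\rho_{j-1})*F$ satisfy $\sum_{j\le n}2^j\|G_j\|_{L^p}^p\le Cn\alpha_n^p$ for $n\ge1$.

By \eqref{osgood} the series $\sum2^{-n}/\omega(2^{-n})$ diverges. By Cauchy's condensation test, so does the sum of $n/\alpha_n=\min\{1,n2^{-n}/\omega(2^{-n})\}$ over the powers of $4$. This is still true after discarding the terms with $\alpha_n>n^2$. We will choose first $\beta\in(0,1)$ small and then $n_0$ large. Let $\tau_n$ be the power of $2$ in $(\beta/(2\alpha_n),\beta/\alpha_n]$. Take a finite set $\mathcal S$ of powers of $4$ such that
\[
n\ge n_0\ \mbox{ and }\ \alpha_n\le n^2\ \mbox{ for }n\in\mathcal S,\qquad\sum_{n\in\mathcal S}n\tau_n\ge400,
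\]
and put $\gamma=\min_{n\in\mathcal S}\frac{c_0}2\,2^{-3n/8}$.

Let $E_1$ be the set of labels such that $\int_0^1|F-\rho_n*F|(t,X_t)\,dt>\frac{c_0}22^{-3n/8}$ for some $n\in\mathcal S$. Then $\mu(E_1)\le C\sum_{n\ge n_0}n^22^{-n/8}\le\eps/2$. For each $n\in\mathcal S$, Prop.~\ref{key} applies on $\Omega\setminus E_1$ with $G=\rho_n*F$, $\delta=2^{-n/8}$ and $\tau=\tau_n$. It gives $\NN_n$ with $\int\NN_n\,d\mu\le C\beta n$.

Say that $n$ is good for $a$ if $\NN_n(a)\le n/200$. For each $n$ this fails on a set of measure at most $C\beta$. Let $E_2$ be the set of labels for which the $n$ that are not good carry more than a quarter of $\sum_{\mathcal S}n\tau_n$. By Markov's inequality $\mu(E_2)\le4C\beta\le\eps/2$. We take $E=E_1\cup E_2$.

Let $a,b$ be as in the statement, and let $\mathcal S'$ be the set of $n\in\mathcal S$ which are good for both. Then $\sum_{\mathcal S'}n\tau_n\ge200$. For $n\in\mathcal S'$ put $T_n=\frac1{200}\sum_{m\in\mathcal S',\,m\ge n}m\tau_m$. We show by decreasing induction on $n\in\mathcal S'$ that
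\begin{equation}\label{claim}
|\xi_t|+|\eta_t|\le2^{-n/16}\qquad\mbox{for }t\in\tau_n\ZZ\cap[0,\min\{T_n,1\}].
\end{equation}
Let $T'=T_n-n\tau_n/200$. On $\tau_n\ZZ\cap[0,\min\{T',1\}]$ we already know that $|\xi_t|+|\eta_t|\le2^{-n/4}$. Indeed, if $n=\max\mathcal S'$, then $T'=0$ and this follows from the choice of $\gamma$. Otherwise it follows from \eqref{claim} for the next element $m\ge4n$ of $\mathcal S'$, because $\tau_n\ZZ\subset\tau_m\ZZ$. Starting from the last of these times, Prop.~\ref{key} gives at the remaining ones
\[
|\xi_t|+|\eta_t|\le3\cdot108^{n/200}\big(2\beta^{-1}n^22^{-n/4}+2^{-n/8}\big)\le2^{-n/16}
\]
if $n_0$ is large. This proves \eqref{claim}. For $n=\min\mathcal S'$ we have $T_n\ge1$, and therefore $\sup_t|\xi_t|\le2^{-n/16}+2R\tau_n\le2^{-n_0/16}+2R/n_0\le\eps$.
\end{proof}

\begin{proof}[Proof of Th.~\ref{main}]
Take two regular flows. Restrict them to the initial data for which both trajectories stay in $B(0,R)$, and let $\mu$ be a small multiple of $\LL$. Prop.~\ref{stab}, applied to the merged family for every $\eps$ and $R$, shows that the positions agree almost everywhere, and hence so do the velocities.

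For \eqref{liouville} we use the superposition principle \cite[Theorem 3.4]{AC}: a nonnegative solution of a continuity equation, with finite mass and integrable flux, is the family of time marginals of a measure on integral curves. Given two solutions with the same initial datum, we couple the two measures so that paired curves start from the same point. After normalization this gives two families satisfying \eqref{family}, and paired curves coincide by Prop.~\ref{stab}. This proves (i).

Let now $F^j$ be as in (iii), for instance mollifications of $F$, and let $Z^j$ be their flows. We have $|V^j|\le|v|+C$ on $[0,1]$ in the bounded case, and $|V^j|^2\le|v|^2+2\phi^j(x)+C$ in the potential case. So the initial data in a given ball whose trajectory leaves $B(0,R)$ have small measure for large $R$, uniformly in $j$. On the other data, the integral of $\int_0^1|F^j-F|(t,X^j)\,dt$ tends to $0$. Prop.~\ref{stab}, applied to the merged families $Z^j,Z^k$, shows that $X^j$ is a Cauchy sequence locally in measure, with values in $C([0,1])$.

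For any continuous $\tilde F$, integrating over the data for which both trajectories stay in $B(0,R)$,
\[
\iint|F^j(t,X^j)-F^k(t,X^k)|\le C\|F^j-\tilde F\|_{L^1}+C\|F^k-\tilde F\|_{L^1}+\iint|\tilde F(t,X^j)-\tilde F(t,X^k)|,
\]
with norms on $[0,1]\times B(0,R)$. Taking $\tilde F$ close to $F$, we see that $V^j$ is also a Cauchy sequence. The limit $Z$ satisfies $Z(t,\cdot)_\#\LL\le\LL$ by Fatou's lemma. The same inequality with $(F,X)$ in place of $(F^k,X^k)$ shows that $Z$ solves \eqref{newton}.

This argument applies on any time interval and in both directions. In particular the inverses of $Z^j(t,\cdot)$ converge to a map $Y$ with $Y_\#\LL\le\LL$. By Lusin's theorem and the bounds on the image measures, compositions pass to the limit. This gives the group law and shows that $Y$ is the inverse of $Z(t,\cdot)$. Finally $\LL=Z(t,\cdot)_\#Y_\#\LL\le Z(t,\cdot)_\#\LL\le\LL$.
\end{proof}

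\section{Optimality of the condition: Proof of Th.~\ref{sharp}}\label{example}

The potential will be a sum of waves with random phases. Each wave gives the particle one kick, and the finest waves act first. The use of randomness to separate particles scale after scale follows \cite{HR,CHR}, and a single step resembles the randomly perturbed standard map of \cite{BXY}. For $p\ge2$ all the scales are present at the same place, as they are in \cite{CK}. A wave then acts only when the trajectory is tangent to its fronts. This tangency plays the role of the turning point in the example of \cite{CJ}.

\subsection{The potential}

We take $d=2$ until Subsection~\ref{noflow}, and write $x=(s,y)$, $v=(u,w)$. Set $h_n=2^{-n}$, $\ell_n=4^{-n}$ and
\[
t_n=\sum_{m\ge1}\Big(\frac23\Big)^{|n-m|}\Big(\frac1{m^2}+\frac{\ell_m}{\omega(\ell_m)}\Big),\qquad\sigma_n=\sum_{m>n}t_m,\qquad a_n=\frac K{t_n}.
\]
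Since \eqref{osgood} fails, $\sum t_n<\infty$. Moreover $2/3\le t_{n+1}/t_n\le3/2$, $a_n\le Kn^2$ and $a_n\ell_n\le K\omega(\ell_n)$.

Let $\chi\ge0$ be smooth, supported in $(-1/2,1/2)$, with integral $1$. Let $\theta_n,\theta_{n,j}$ be independent and uniform in $[0,2\pi]$. If $p\ge2$ (case A), define
\[
\phi_n=a_nh_n^3\,\mathrm{Re}\Big(b_n(s)\,e^{i(y-(s-\sigma_n)^2/2)/\ell_n}\Big),\qquad b_n(s)=\sum_{|j|\le2^{n-1}}\chi\Big(\frac s{h_n}-j\Big)e^{i\theta_{n,j}} .
\]
If $p<2$ (case B), define
\[
\phi_n=a_n\ell_n\,\chi\Big(\frac{s-\sigma_n}{\ell_n}\Big)\cos\Big(\frac y{\ell_n}+\theta_n\Big).
\]
We put $\phi^N=\sum_{n=n_0}^N\phi_n$ and $\phi=\phi^\infty$.

The parameters are chosen in this order: $K$ large, $\eps=1/M$ small, $n_0$ large. In the estimates on trajectories, $C$ and $O(\cdot)$ depend only on $\chi$, and a subscript $K$ indicates a dependence on $K$. Constants $C'$ may depend on all the parameters, but not on $N$ or on the trajectories. Finally $o(1)$ tends to $0$ as $n_0\to\infty$ for fixed $K,\eps$, uniformly in everything else. We may assume that $a_n\ge1$ for $n\ge n_0-1$, and that $\phi^N=0$ for $|s|\ge3/4$.

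In both cases, the norm of $\nabla^k\phi_n$ in $L^p$ of a compact set is at most a constant times $a_n\ell_n^{2-\nu-k}$. So for $\ell_m\le|h|\le4\ell_m$, the left side of \eqref{H} is at most a constant times
\[
\sum_na_n\ell_n^{1-\nu}\min\{1,|h|^2/\ell_n^2\}\le Ca_m\ell_m^{1-\nu}\le CK|h|^{-\nu}\omega(|h|).
\]
Here we used that the terms decrease geometrically on both sides of $n=m$. In case A this remains true with $\min\{1,|h|/\ell_n\}$, which gives the pointwise bound in Th.~\ref{sharp}.

The function $q(s)=\sum_{n\ge n_0}\sup_y|\nabla\phi_n(s,y)|$ satisfies $\int(q+q^2)\,ds=o(1)$, and $\sup|\phi^N|=o(1)$. In case A we also have $\sup q=o(1)$ and $\phi\in C^1$. In case B, $\phi$ is continuous, and smooth outside $\{s=0\}$.

We look at trajectories crossing the strip $|s|\le1$ from left to right, with energy $e\in(1/2-\eps,1/2+\eps)$ and with $|w|<2\eps$ at some point. The energy is conserved; in case B this is because the line $s=0$ is crossed transversally and the velocity is continuous. With $s\in[-1,1]$ as variable, the equations for the potential $\phi^N$, $N\le\infty$, become
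\begin{equation}\label{reduced}
y'=\frac wu,\qquad w'=-\frac{\partial_y\phi^N}u,\qquad u=\sqrt{2e-2\phi^N-w^2}.
\end{equation}
We call these solutions \emph{orbits}. They satisfy $|w|\le3\eps$, $u=1+O(\eps)$ and $|u'|+|w'|+|y''|\le Cq$. System \eqref{reduced} is Hamiltonian, with Hamiltonian $-u$. So for finite $N$ the map $T^N_e$, which sends $(y,w)$ at $s=-1$ to $(y,w)$ at $s=1$, preserves area.

The \emph{clock} of an orbit is $c(s)=s-y'(s)$ in case A, and $c(s)=s$ in case B. It satisfies $c'=1+o(1)$. The wave $\phi_n$ acts when the clock is close to $\sigma_n$.

\subsection{The difference between two orbits}

Take two orbits with the same $e$ and $N$, and clocks $c,\tilde c$. Put $\xi=\tilde y-y$, $\eta=\tilde w-w$ and
\[
Q_n(s)=-\int_0^1\partial_y^2\phi_n(s,y+\lambda\xi)\,d\lambda .
\]

\begin{lem}\label{osc}
Let $J$ be an interval, and let $d_n$ be the distance from $\sigma_n$ to the union of the segments $[c(s),\tilde c(s)]$, $s\in J$. Then
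\[
\Big|\int_JQ_n\Big|\le\frac{Ca_nh_n}{h_n+d_n},\qquad\Big|\int_J\frac{Q_n}u-\int_JQ_n\Big|\le\frac{C\eps\,a_nh_n}{h_n+d_n}.
\]
\end{lem}

\begin{proof}
The second bound follows from the first one, used on subintervals, by an integration by parts. In case B the first bound is clear. In case A, write $h=h_n$ and $\psi=y+\lambda\xi-(s-\sigma_n)^2/2$. Then $|\psi'|\ge d_n$ and $\psi''=-1+o(1)$, and we must show that
\begin{equation}\label{vdc}
\Big|\int_Jb_n\,e^{i\psi/h^2}ds\Big|\le\frac{Ch^2}{h+d_n}.
\end{equation}
The set where $|\psi'|\le h$ has length at most $4h$, and it is empty if $d_n>h$. On the remaining intervals, of which there are at most two, $|\psi'|\ge D:=\max\{h,d_n\}$. One integration by parts leaves $O(h^2/D)$ and the term $ih^2\int(b_n'/\psi')e^{i\psi/h^2}$. Since $|b_n^{(k)}|\le Ch^{-k}$, a second one bounds this term by
\[
\frac{Ch^3}{D^2}+C\int\Big(\frac{h^2}{|\psi'|^2}+\frac{h^3}{|\psi'|^3}\Big)ds\le\frac{Ch^2}D.\qedhere
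\]
\end{proof}

We say that the wave $n$ is \emph{far} on $J$ if $d_n\ge t_n/4$. The far waves contribute at most $CK\sum_{n\ge n_0}n^42^{-n}=o(1)$ to the function
\[
B(s)=\sum_{n=n_0}^N\int_S^s\frac{Q_n}u,\qquad S,s\in J .
\]
Subtracting the two systems \eqref{reduced}, we find
\begin{equation}\label{diff}
\xi'=(1+O(\eps))\,\eta+O(q|\xi|),\qquad(\eta-B\xi)'=-B\xi'+O(q|\eta|+q^2|\xi|).
\end{equation}
If $N=\infty$ and all but finitely many waves are far, the series defining $B$ converges uniformly, and \eqref{diff} is obtained by integrating by parts term by term. Gronwall's lemma for $|\xi|+|\eta-B\xi|/a$ now gives the following implication, for any $a\ge1$ and $r=|\xi|+|\eta|/a$:
\begin{equation}\label{gron}
|J|\le2K/a\ \mbox{ and }\ \sup_J|B|\le Ca\qquad\Longrightarrow\qquad\max_Jr\le C_K\min_Jr .
\end{equation}

A first consequence is \emph{backward uniqueness} for $N=\infty$. Suppose that two orbits agree at $s_1$. If $c(s_1)\le0$, all the waves are far on $[-1,s_1]$. If $c(s_1)>0$, all but finitely many are far near $s_1$. In either case \eqref{gron} shows that the orbits agree just before $s_1$, and hence on $[-1,s_1]$.

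So the value $z=(y,w)$ at $s=1$ determines the orbit, and in particular its value $\pi_e(z)$ at $s=-1$. By Ascoli's theorem and uniqueness, this orbit depends continuously on $(e,z)$, and it is the limit of the orbits for $\phi^N$ which end at $z$.

\subsection{Separation of orbits}

\begin{lem}\label{sep}
Let $N<\infty$ and $|e-1/2|<\eps$. If $z,\tilde z\in\mathcal R:=(-1,1)\times(-\eps,\eps)$ and $|z-\tilde z|\ge h_N$, then
\[
\EE\,|T_e^Nz-T_e^N\tilde z|^{-1/4}\le C'.
\]
\end{lem}

\begin{proof}
Consider the orbits issued from $z$ and $\tilde z$. For $n_0-1\le n\le N+1$, define $S_n$ by $c(S_n)=\sigma_n-Mh_n$. Then $|S_n|\le1/4$, and $J_n=[S_n,S_{n-1}]$ has length $t_n(1+o(1))$. Put
\[
r_n=|\xi(S_n)|+|\eta(S_n)|/a_n,\qquad W_n=(\ell_n/r_n)^{1/4}.
\]
We are going to prove that
\begin{equation}\label{drift}
\EE\,W_{n-1}\le\tfrac12\EE\,W_n+C',\qquad n_0\le n\le N .
\end{equation}

\emph{Step 1: a rough bound.} On $J_n$ let $r=|\xi|+|\eta|/a_n$, so that $r_{n-1}\ge\frac23r(S_{n-1})$. On a subinterval where $r\le\ell_n$, the two clocks differ by at most $Ca_n\ell_n\le h_n$. There, all the waves other than $n$ and $n-1$ are far, and $d_{n-1}\ge Mh_n$. By Lemma~\ref{osc}, the wave $n$ contributes $O(a_n)$ to $B$, and all the others together contribute $O(\eps a_n)$. By \eqref{gron} and continuity,
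\begin{equation}\label{persist}
\min\{r(s),\ell_n\}\le C_K\min\{r(s'),\ell_n\}\qquad\mbox{for all }s,s'\in J_n .
\end{equation}
This also holds for $n=N+1$. If $r_n\ge\eps^2\ell_n/C_K$, it follows that $W_{n-1}\le C'$. In Steps 2 and 3 we assume the opposite inequality, so that $r\le C_Kr_n\le\eps^2\ell_n$ on $J_n$.

\emph{Step 2: the kick.} Take $S=S_n$ in the definition of $B$. We claim that
\begin{equation}\label{kick}
B(s)=a_n(\kappa+O(\eps))\quad\mbox{on }[S_n+2Mh_n,S_{n-1}],\qquad\kappa=\kappa_0+\kappa_1\cos(\theta+\theta'),
\end{equation}
where $|\kappa_0|\le C$, $1/2\le\kappa_1\le1$, and $\theta$ is the random phase of a bump located to the right of $S_n$. The choice of this bump is determined by $S_n$, and $\kappa_0,\kappa_1,\theta'$ do not depend on $\theta$.

After $S_n+2Mh_n$ we have $d_n\ge Mh_n/2$. So by Lemma~\ref{osc} it is enough to compute the integral of $Q_n$ over $[S_n,S_n+2Mh_n]$. In case B, $y+\lambda\xi=y(\sigma_n-\ell_n/2)+O(\eps\ell_n)$ across the support of $\phi_n$. This gives \eqref{kick} with $\kappa=\cos(\theta_n+y(\sigma_n-\ell_n/2)/\ell_n)$.

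In case A, put $S^*=S_n+Mh_n$. The function $y-(s-\sigma_n)^2/2$ has derivative $Mh_n$ at $S_n$ and second derivative $-1+o(1)$. On our interval it therefore equals $\psi^0+o(1)\ell_n$, where $\psi^0=\psi^*-(s-S^*)^2/2$ and the constant $\psi^*$ is determined by $S_n$ and $y(S_n)$. Since $|\xi|\le\eps^2\ell_n$, the integral of $Q_n$ is $a_n(\kappa+O(\eps))$, with
\[
\kappa=\frac1{h_n}\mathrm{Re}\int_{S_n}^{S_n+2Mh_n}b_n\,e^{i\psi^0/\ell_n}\,ds .
\]
By \eqref{vdc}, $|\kappa|\le C$. Let $j$ be the integer nearest to $S^*/h_n$ (the smaller one in case of a tie) and $\theta=\theta_{n,j}$. The $j$-th bump of $b_n$ contributes $\kappa_1\cos(\theta+\theta')$, where $\kappa_1=|\int\chi(s)e^{-i(s-s_0)^2/2}ds|$ for some $|s_0|\le1/2$. Thus $\cos(1/2)\le\kappa_1\le1$, and \eqref{kick} is proved.

\emph{Step 3: averaging over $\theta$.} By \eqref{diff},
\[
\eta(s)=\eta(S_n)+B(s)\xi(S_n)+\int_{S_n}^s(B(s)-B(s'))\,\xi'(s')\,ds'+o(1)\,a_nr_n .
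\]
The integral of $|\xi'|$ is at most $C_Kr_n$ over $J_n$, and it is $o(1)r_n$ over $[S_n,S_n+2Mh_n]$. Put
\[
\eta^*=\eta(S_n)/a_n+\kappa\,\xi(S_n),\qquad\xi^*=\xi(S_n)+K\eta^* .
\]
Then \eqref{kick} gives $\eta(s)/a_n=\eta^*+O_K(\eps r_n)$ for $s\ge S_n+2Mh_n$. Integrating $\xi'$ and using $a_nt_n=K$, we get $\xi(S_{n-1})=\xi^*+O_K(\eps r_n)$. On the other hand $|\xi^*|+|\eta^*|\ge r_n/C_K$, as one sees by inverting the two shears. So $r_{n-1}\ge|\xi^*|/3$ if $\eps$ is small in terms of $K$.

Now $\xi^*=A+A'\cos(\theta+\theta')$, with $A=(1+K\kappa_0)\xi(S_n)+K\eta(S_n)/a_n$ and $A'=K\kappa_1\xi(S_n)$. These satisfy $|A|+|A'|\ge Kr_n/C$. The critical points of the cosine are nondegenerate, so
\[
\int_0^{2\pi}|A+A'\cos\theta|^{-1/4}d\theta\le C(|A|+|A'|)^{-1/4}\le C(Kr_n)^{-1/4}.
\]
Changing the phase of a bump located to the right of $S_n$ changes neither $S_n$ nor the two orbits up to $S_n$. Hence the event that $r_n<\eps^2\ell_n/C_K$ and that a given bump is selected does not depend on the phase of that bump. On this event, the mean of $W_{n-1}$ over this phase, the others being fixed, is at most $CK^{-1/4}W_n$. For $K$ large this gives \eqref{drift}.

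\emph{Step 4: the two ends.} On a subinterval of $[-1,S_{N+1}]$ where $|\xi|+|\eta|\le h_N$, both clocks are at most $\sigma_{N+1}$, so all the waves of $\phi^N$ are far. By \eqref{gron} with $a=1$, we have $|\xi|+|\eta|\ge h_N/C_K$ at $S_{N+1}$. Hence $r_{N+1}\ge\ell_{N+1}$, and \eqref{persist} gives $W_N\le C'$. By \eqref{drift}, $\EE\,W_{n_0-1}\le C'$. Similarly, all the waves are far on a subinterval of $[S_{n_0-1},1]$ where $|\xi|+|\eta|\le h_{n_0}$. So $|T^N_ez-T^N_e\tilde z|\ge\min\{r_{n_0-1},h_{n_0}\}/C_K$, and the lemma follows.
\end{proof}

\subsection{Non existence of a flow}\label{noflow}

Let $\mathcal O$ be the set of $(e,z)=(e,y,w)$ with $|e-1/2|<\eps$, $|y|<1/2$ and $|w|<\eps/2$. On this set $\pi_e(z)\in\mathcal R$. Cut $\mathcal R$ into $4^k$ equal open rectangles similar to it, and put
\[
\mathcal I_k=4^k\iiint|z-\tilde z|^{-1/4}\,de\,dz\,d\tilde z .
\]
The integral is over the $(e,z),(e,\tilde z)\in\mathcal O$ such that $\pi_e(z)$ and $\pi_e(\tilde z)$ are distinct points of the same rectangle. The maps $(T_e^N)^{-1}$ preserve area and converge to $\pi_e$. So Fatou's lemma gives $(\pi_e)_\#\LL\le\LL$ and, with Lemma~\ref{sep}, $\EE\,\mathcal I_k\le C'$. We fix from now on a realization of the phases for which $\liminf_k\mathcal I_k<\infty$.

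Then $(e,z)\mapsto(e,\pi_e(z))$ \emph{is not injective on any subset of $\mathcal O$ of positive measure}. Otherwise it would be injective on a compact set $\mathcal A$ of positive measure, with a uniformly continuous inverse. By the Cauchy--Schwarz inequality, the triples in $\mathcal I_k$ with $(e,z),(e,\tilde z)\in\mathcal A$ have measure at least $4^{-k}\LL(\mathcal A)^2$. On these triples $|z-\tilde z|\to0$ uniformly as $k\to\infty$. This would force $\mathcal I_k\to\infty$.

We return to \eqref{newton} in $\RR^d$, with additional variables $z''=(x'',v'')$ if $d>2$. Multiply $\phi$ by a smooth compactly supported function of $(y,x'')$, equal to $1$ for $|y|,|x''|\le5$. The bounds on $\nabla^k\phi_n$ are preserved, and the trajectories below are not affected. Let $\mathcal P$ be the set of $P=(t_0,e,z,z'')$ with $0<t_0<1/4$, $(e,z)\in\mathcal O$ and $|z''|<1$. Let $Y_t(P)$, $0\le t\le3$, be the trajectory which enters the strip at time $t_0$, follows the orbit of energy $e$ ending at $z$, and has initial datum $z''$ in the other variables.

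The crossing time is $2+O(\eps)$ and is a continuous function of $(e,z)$. Outside the strip the motion is free and $ds\,du=dt\,de$. Thus $Y_3$ is continuous, injective and measure preserving. The same holds for finite $N$, so Liouville's theorem and Fatou's lemma give $(Y_t)_\#\LL\le\LL$ for all $t$. But $Y_0(P)$ is a function of $(t_0,e,\pi_e(z),z'')$. By Fubini's theorem, $Y_0$ is not injective on any set of positive measure.

Suppose that a regular flow $Z$ exists on some $[0,T]$. By composition, one exists on $[0,3]$. Consider the open set of initial data which enter the strip at a time $t_0\in(0,1/4)$, with $|e-1/2|<\eps$, $|y|<1/4$, $|w|<\eps/4$, and which have $|z''|<1$. Every solution issued from this set is one of the $Y(P)$. By Lusin's theorem, this set contains a compact set $\mathcal K$ of positive measure on which $Z$ solves \eqref{newton} and $Z(3,\cdot)$ is continuous. Since $Z$ is regular, $Z(3,\mathcal K)$ has positive measure. But $Y_0$ is injective on $Y_3^{-1}(Z(3,\mathcal K))$, a contradiction.

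Finally, there are disjoint dyadic cubes $U_1,U_2\subset\mathcal P$ such that the measures $g_i=(Y_0)_\#(1_{U_i}\LL)$ are not mutually singular. Otherwise $Y_0$ would be injective outside a null set. Put $g=\min\{g_1,g_2\}\neq0$ and
\[
f_i(t)=(Y_t)_\#\big(1_{U_i}\,(g/g_i)\circ Y_0\;\LL\big),\qquad i=1,2 .
\]
These are compactly supported solutions of \eqref{liouville} with $0\le f_i\le1$ and $f_i(0)=g$. They are mutually singular at time $3$. This ends the proof of Th.~\ref{sharp}.\qed

\section{Control of the distance: Proof of Prop.~\ref{key}}\label{control}

We fix a family of curves and $\delta>0$. A measurable set $\Gamma\subset\Omega$ is called \emph{$\lambda$-straight} on $J=[s,s+\theta]$ if, for all $a,b\in\Gamma$,
\begin{equation}\label{straight}
|\eta_{s+\theta}-\eta_s|+\frac1\theta\int_J|\eta_t-\eta_s|\,dt\le\lambda\,D_\theta(s).
\end{equation}
Throughout, $\lambda_0\in(0,1)$ is a small constant depending only on $d$, and $c_0=\lambda_0/16$.

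\subsection{Two lemmas on negative Sobolev norms}

For $\theta>0$ put $|(x,v)|_\theta^2=|x|^2/\theta^2+|v|^2$ and $\nabla^\theta=(\theta\nabla_x,\nabla_v)$. With the unitary Fourier transform, define
\[
\|f\|_{m,\theta}^2=\iint(1+\theta^2|\kappa|^2+|\zeta|^2)^m\,|\hat f(\kappa,\zeta)|^2\,d\kappa\,d\zeta .
\]
Let $M_\theta$ be the maximal operator for the balls of $|\cdot|_\theta$. It is bounded on $L^2$, and for $\varphi\in H^1$ and $z,z'$ outside a null set,
\begin{equation}\label{maximal}
|\varphi(z)-\varphi(z')|\le C|z-z'|_\theta\big(M_\theta|\nabla^\theta\varphi|(z)+M_\theta|\nabla^\theta\varphi|(z')\big),
\end{equation}
see \cite{St,CD}. By scaling the constants do not depend on $\theta$. The usual proof, through Poincar\'e's inequality, applies equally to functions with values in a separable Hilbert space.

We also use McShane's extension formula. If a bounded real function $\psi$ on $\Gamma$ and a map $W:\Gamma\to\RR^{2d}$ satisfy $|\psi(a)-\psi(b)|\le\eps(|W(a)-W(b)|_\theta+\delta)$, then
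\begin{equation}\label{mcshane}
u(z)=\inf_{b\in\Gamma}\big(\psi(b)+\eps|z-W(b)|_\theta\big)
\end{equation}
is $\eps$-Lipschitz for $|\cdot|_\theta$, and $|\psi-u(W)|\le\eps\delta$ on $\Gamma$.

\begin{lem}\label{compare}
Let $W,W':\Gamma\to\RR^{2d}$ be bounded, with $W_\#\mu\le\LL$ and $W'_\#\mu\le\LL$. Assume that for all $a,b\in\Gamma$,
\[
|(W'-W)(a)-(W'-W)(b)|_\theta\le\eps\,(|W(a)-W(b)|_\theta+\delta).
\]
If $\eps$ is small in terms of $d$, then for all $h\in L^2(\Gamma)$,
\[
\|W'_\#(h\mu)\|_{-1,\theta}\le(1+C\eps)\|W_\#(h\mu)\|_{-1,\theta}+C\eps\delta\|h\|_{L^2},
\]
with $C=C(d)$. The same holds with $W$ and $W'$ exchanged.
\end{lem}

\begin{proof}
Apply \eqref{mcshane} to each coordinate of $W'-W$ in an orthonormal basis for $|\cdot|_\theta$. We get a map $\Psi$ such that $\Psi-\mathrm{Id}$ is $C\eps$-Lipschitz and $|W'-\Psi(W)|_\theta\le C\eps\delta$. It is bi-Lipschitz, with Jacobian $1+O(\eps)$. So for a test function $\varphi$ we have $\|\varphi\circ\Psi\|_{1,\theta}\le(1+C\eps)\|\varphi\|_{1,\theta}$. Both $W'$ and $\Psi(W)$ have bounded densities, so \eqref{maximal} gives
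\[
\|\varphi(W')-\varphi(\Psi(W))\|_{L^2(\Gamma)}\le C\eps\delta\|\varphi\|_{1,\theta}.
\]
The estimate follows by duality. The hypothesis with $W,W'$ exchanged holds with $2\eps$ in place of $\eps$.
\end{proof}

The second lemma concerns free transport. Write $f^r(x,v)=f(x-rv,v)$, and let $P_\theta(r)=\frac1\pi\frac\theta{\theta^2+r^2}$ be the Poisson kernel. The exact value $2$ of the constant below will allow us to go through arbitrarily many scales without loss.

\begin{lem}\label{poisson}
For all $f\in L^2(\RR^{2d})$ and $\theta>0$,
\[
\int_\RR P_\theta(r)\,\|f^r\|_{-1,\theta}^2\,dr+\frac12\|f\|_{-2,2\theta}^2\le2\,\|f\|_{-1,2\theta}^2 .
\]
\end{lem}

\begin{proof}
Since $\widehat{f^r}(\kappa,\zeta)=\hat f(\kappa,\zeta+r\kappa)$, this is an inequality between multipliers. For $\kappa\ne0$ write $\zeta=\sigma\kappa+\zeta_\perp$ with $\zeta_\perp\cdot\kappa=0$. Put $c=\theta|\kappa|$, $b=(1+c^2+|\zeta_\perp|^2)^{1/2}$ and $A=1+4c^2+|\zeta|^2$. Then
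\[
\frac1{1+c^2+|\zeta-r\kappa|^2}=\frac\pi{b|\kappa|}\,P_{b/|\kappa|}(\sigma-r).
\]
Using $P_\theta*P_{\theta'}=P_{\theta+\theta'}$ and $(b+c)^2\ge b^2+3c^2$, we obtain
\[
\int_\RR\frac{P_\theta(r)\,dr}{1+c^2+|\zeta-r\kappa|^2}=\frac{1+c/b}{(b+c)^2+\sigma^2|\kappa|^2}\le\frac{1+c/b}A .
\]
Finally $1-\frac cb\ge\frac12(1-\frac{c^2}{b^2})\ge\frac1{2(1+c^2)}\ge\frac1{2A}$. So the right side is at most $\frac2A-\frac1{2A^2}$.
\end{proof}

\subsection{Averaging along a straight set}

Let $Z_{s\to t}=(X_s+(t-s)V_s,V_s)$ be the free continuation of the curves from time $s$ to time $t\in\RR$. For $h\in L^2(\Gamma)$ put $h_{s\to t}=(Z_{s\to t})_\#(h\mu)$. We have $(Z_{s\to t})_\#\mu\le\LL$, hence $h_{s\to t}\in L^2$. Also $h_{s\to t+r}=(h_{s\to t})^r$.

In this subsection $I=[s_0,s_0+\tau]$ is a dyadic interval, $\tau_k=2^{-k}\tau$ and $\lambda_k=2^{-k/4}\lambda_0$. We assume that
\begin{equation}\label{hyp}
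\mbox{$\Gamma$ is $\lambda_k$-straight on each dyadic $J\subset I$ of length $\tau_k$, for $1\le k\le m$.}
\end{equation}
Nothing is assumed on $I$ itself. We consider $g=\sum_{k=1}^mg_k$, where $g_k\in L^2(I\times\RR^d)$ has spectrum in $B(0,4/\tau_k)$, and we write
\[
[g]^2=\sum_{k=1}^m\tau_k^{-1}\|g_k\|^2_{L^2(I\times\RR^d)} .
\]

\begin{prop}\label{average}
Under \eqref{hyp}, for all $h\in L^2(\Gamma)$,
\[
\Big|\int_\Gamma h\int_Ig(t,X_t)\,dt\,d\mu\Big|\le C\,[g]\,\mathcal B,\qquad\mbox{where }\ \mathcal B=\tau\big(\|h_{s_0\to s_0}\|_{-1,\tau}+\delta\|h\|_{L^2}\big).
\]
The constant $C$ depends only on $d$ and $R$.
\end{prop}

\begin{proof}
Put $K_k=2^{k/16}$. Let $I_k$ be the set of times at distance at most $\sum_{j>k}K_j\tau_j$ from $I$; this sum is at most $CK_k\tau_k$. For $t\in I_k$, let $[t]_k$ be the left endpoint of the dyadic subinterval of $I$ of length $\tau_k$ nearest to $t$. Then $|t-[t]_k|\le CK_k\tau_k$. For $0\le k\le m$, define
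\[
\mathcal E_k=\tau_k\int_{I_k}\|h_{[t]_k\to t}\|_{-1,\tau_k}^2\,dt,\qquad\mathcal D_k=\tau_k\int_{I_k}\|h_{[t]_k\to t}\|_{-2,\tau_k}^2\,dt\le\mathcal E_k .
\]

\emph{Step 1.} We prove that
\begin{equation}\label{energy}
\max_{k\le m}\mathcal E_k+\sum_{k\le m}\mathcal D_k\le C\mathcal B^2 .
\end{equation}
On $I_0$ we have $[t]_0=s_0$ and $|t-s_0|\le C\tau$, so $\mathcal E_0\le C\mathcal B^2$. Fix $k<m$ and write $\theta=\tau_{k+1}$, $K=K_{k+1}$. Lemma~\ref{poisson} with $f=h_{[t]_k\to t}$, integrated over $t\in I_k$, yields
\begin{equation}\label{step}
\theta\int_{I_{k+1}}\int_{|t-t'|\le K\theta}P_\theta(t'-t)\,\|h_{[t]_k\to t'}\|_{-1,\theta}^2\,dt\,dt'\le\mathcal E_k-\tfrac14\mathcal D_k .
\end{equation}
Here we have discarded part of the domain of integration, noting that $t\in I_k$ on the part which remains.

For such $t,t'$, the times $[t]_k$ and $[t']_{k+1}$ are joined by at most $CK$ dyadic intervals $J=[s,s']\subset I$ of length $\theta$, all within distance $CK\theta$ of $t'$. For one of them, put $W=Z_{s\to t'}$ and $W'=Z_{s'\to t'}$. Then
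\[
(W'-W)(a)-(W'-W)(b)=\Big(\int_J(\eta_r-\eta_s)\,dr+(t'-s')(\eta_{s'}-\eta_s),\ \eta_{s'}-\eta_s\Big).
\]
By \eqref{hyp}, the norm $|\cdot|_\theta$ of this vector is at most
\[
CK\lambda_{k+1}D_\theta(s)\le CK^2\lambda_{k+1}\big(|W(a)-W(b)|_\theta+\delta\big).
\]
So Lemma~\ref{compare} applies with $\eps=CK^2\lambda_{k+1}\le C\lambda_0$, if $\lambda_0$ is small. We use it at most $CK$ times. As $K^3\lambda_{k+1}\le2^{-k/16}$, we get
\[
\|h_{[t']_{k+1}\to t'}\|_{-1,\theta}\le(1+C2^{-k/16})\|h_{[t]_k\to t'}\|_{-1,\theta}+C\delta\|h\|_{L^2}.
\]
The mass of $P_\theta$ on $[-K\theta,K\theta]$ is at least $(1+C/K)^{-1}$, and $|I_{k+1}|\le C\tau$. So Minkowski's inequality and \eqref{step} give
\[
\mathcal E_{k+1}^{1/2}\le(1+C2^{-k/16})\big(\mathcal E_k-\tfrac14\mathcal D_k\big)^{1/2}+C2^{-k/2}\mathcal B .
\]
This shows first that $\mathcal E_k\le C\mathcal B^2$ for all $k\le m$. Squaring, it then gives $\mathcal E_{k+1}\le\mathcal E_k-\frac14\mathcal D_k+C2^{-k/16}\mathcal B^2$. Summing over $k<m$ and using $\mathcal D_m\le\mathcal E_m$, we obtain \eqref{energy}.

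\emph{Step 2.} We prove that for $1\le k\le m$ and almost every $t\in I$, with $s=[t]_k$ and $\theta=\tau_k$,
\begin{equation}\label{test}
\Big|\int_\Gamma h\,g_k(t,X_t)\,d\mu\Big|\le C\|g_k(t)\|_{L^2}\big(\|h_{s\to t}\|_{-2,\theta}+\lambda_k\|h_{s\to t}\|_{-1,\theta}+\delta\|h\|_{L^2}\big).
\end{equation}
Write $W=Z_{s\to t}=(W_1,V_s)$. By \eqref{hyp}, the values of $(X_t-W_1)/\theta$ at $a$ and $b$ differ by at most $C\lambda_k(|W(a)-W(b)|_\theta+\delta)$. So \eqref{mcshane} provides $u:\RR^{2d}\to\RR^d$ with
\[
|\nabla^\theta u|\le C\lambda_k,\qquad|X_t-W_1-\theta u(W)|\le C\theta\delta\quad\mbox{on }\Gamma .
\]
Let $\bar u$ be a mollification of $u$ at scale $1$ for $|\cdot|_\theta$. Then $|u-\bar u|+|\nabla^\theta\bar u|+|(\nabla^\theta)^2\bar u|\le C\lambda_k$. Take $\chi_R\in C_c^\infty(\RR^d)$ equal to $1$ on $B(0,R)$, and set
\[
\varphi_\sigma(x,v)=\chi_R(v)\,g_k\big(t,\,x+\theta[\bar u+\sigma(u-\bar u)](x,v)\big),\qquad0\le\sigma\le1 .
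\]
If $\lambda_0$ is small, the argument of $g_k$ is a bi-Lipschitz function of $x$, uniformly in $v$ and $\sigma$. By the assumption on the spectrum, $\theta^j\|\nabla^jg_k(t)\|_{L^2}\le4^j\|g_k(t)\|_{L^2}$. The chain rule and a change of variable in $x$ then give
\[
\|\varphi_0\|_{2,\theta}\le C\|g_k(t)\|_{L^2},\qquad\|\varphi_1-\varphi_0\|_{1,\theta}\le\int_0^1\|\partial_\sigma\varphi_\sigma\|_{1,\theta}\,d\sigma\le C\lambda_k\|g_k(t)\|_{L^2}.
\]
So $\int_\Gamma h\,\varphi_1(W)\,d\mu=\iint h_{s\to t}\,\varphi_1$ is bounded by the first two terms in \eqref{test}. Moreover $X_t$ and $W_1+\theta u(W)$ both have bounded densities in $\RR^d$, since velocities are at most $R$. The analogue of \eqref{maximal} in $\RR^d$ gives
\[
\|g_k(t,X_t)-\varphi_1(W)\|_{L^2(\Gamma)}\le C\theta\delta\|\nabla g_k(t)\|_{L^2}\le C\delta\|g_k(t)\|_{L^2},
\]
which proves \eqref{test}.

We integrate \eqref{test} over $I$ and sum over $k$. By the Cauchy--Schwarz inequality, the result is at most
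\[
C\,[g]\,\Big(\sum_{k=1}^m\big(\mathcal D_k+\lambda_k^2\mathcal E_k+2^{-k}\mathcal B^2\big)\Big)^{1/2},
\]
and we conclude with \eqref{energy}.
\end{proof}

By duality, this becomes a Lipschitz bound on $U_t(a)=\int_{s_0}^tg(r,X_r(a))\,dr$.

\begin{cor}\label{pointwise}
Under \eqref{hyp}, there is $H:\Gamma\to[0,\infty]$ with $\|H\|_{L^2}\le C\tau[g]$ such that, for all $a,b\in\Gamma$,
\[
|U_{s_0+\tau}(a)-U_{s_0+\tau}(b)|+\frac1\tau\int_I|U_t(a)-U_t(b)|\,dt\le D_\tau(s_0)\,(H(a)+H(b)).
\]
\end{cor}

\begin{proof}
We may assume that $g$ is scalar. Equip $H^{-1}(\RR^{2d})$ with the norm $\|\cdot\|_{-1,\tau}$. By Prop.~\ref{average} applied to $1_{[s_0,t]}\,g$, the map $(h_{s_0\to s_0},\delta h)\mapsto\int_\Gamma hU_t\,d\mu$ is a linear form of norm at most $C\tau[g]$ on a subspace of $H^{-1}\times L^2(\Gamma)$. Riesz' theorem in the closure of this subspace gives $\varphi_t\in H^1$ and $w_t\in L^2(\Gamma)$ with
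\[
U_t=\varphi_t(Z_{s_0})+\delta w_t\quad\mbox{a.e.\ on }\Gamma,\qquad\|\varphi_t\|_{1,\tau}+\|w_t\|_{L^2}\le C\tau[g].
\]
They are continuous in $t$, by the same proposition applied to $1_{[t,t']}\,g$.

Let $\mathcal H$ be the $L^2$ space on $I$ for the sum of $dt/\tau$ and the Dirac mass at $s_0+\tau$. We regard $U,\varphi,w$ as functions with values in $\mathcal H$. By Fubini's theorem, $U=\varphi(Z_{s_0})+\delta w$ almost everywhere on $\Gamma$, with the same bounds on $\varphi$ and $w$. By \eqref{maximal} we may take
\[
H=C\big(M_\tau\|\nabla^\tau\varphi\|_{\mathcal H}\big)(Z_{s_0})+C\|w\|_{\mathcal H},
\]
with $H=\infty$ on the exceptional null set.
\end{proof}

\subsection{Construction of straight sets}

We now make the assumptions of Prop.~\ref{key}. For an interval $J$, put
\[
\mathcal M(J)=\sum_{j=0}^n2^j\|G_j\|^p_{L^p(J\times\RR^d)} .
\]
This quantity is additive in $J$.

\begin{lem}\label{good}
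For each dyadic interval $I$ there is a set $B_I\subset\Omega$ with $\mu(B_I)\le C|I|^p\mathcal M(I)$ such that $\Omega\setminus B_I$ is $\lambda_0$-straight on $I$.
\end{lem}

\begin{proof}
Let $\mathcal J$ consist of $I$ and of its dyadic subintervals of length at least $2^{-n}$. For $J\in\mathcal J$ put $\lambda_J=\lambda_0(|J|/|I|)^{1/4}$, so that $\lambda_J\ge\lambda_02^{-n/4}$. Starting from the shortest intervals, we construct sets $E_J$ such that
\begin{equation}\label{EJ}
\mu(E_J)\le C\big(|J|/\lambda_J\big)^p\mathcal M(J),\qquad\Omega\setminus\bigcup_{J'\in\mathcal J,\,J'\subset J}E_{J'}\ \mbox{ is $\lambda_J$-straight on }J .
\end{equation}
The lemma follows with $B_I=\bigcup_{J\in\mathcal J}E_J$, because the intervals of length $2^{-k}|I|$ contribute at most $C2^{-3kp/4}|I|^p\mathcal M(I)$ to its measure.

Let $J=[s,s+\theta]\in\mathcal J$ with $\theta=2^{-l}$, and suppose that $E_{J'}$ is constructed for all $J'\subsetneq J$ in $\mathcal J$. Let $\Gamma$ be the complement of the union of these sets. If $l<n$, then $\Gamma$ satisfies \eqref{hyp} on $J$ with $m=n-l$.

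We cut the force at height $\Lambda=\lambda_J/\theta$. On $J\times\RR^d$ write $G_j=g_j+\tilde g_j$, with
\[
g_j=\rho_{j+1}*(G_j1_{|G_j|\le\Lambda}),\qquad\tilde g_j=\rho_{j+1}*(G_j1_{|G_j|>\Lambda}).
\]
These functions have spectrum in $B(0,2^{j+2})$, and
\begin{equation}\label{split}
\sum_j2^j\|g_j\|_{L^2}^2\le C\Lambda^{2-p}\mathcal M(J),\qquad\sum_j2^j\|\tilde g_j\|_{L^1}\le C\Lambda^{1-p}\mathcal M(J).
\end{equation}
For $f=g_j$ or $f=\tilde g_j$, put $f^\sharp(t,x)=2^j|f(t,x)|+\sup_{B(x,2^{-j})}|\nabla f(t,\cdot)|$. Then
\[
|f(t,x)-f(t,x')|\le|x-x'|\,(f^\sharp(t,x)+f^\sharp(t,x')).
\]
Since $\nabla f=\nabla\rho_{j+2}*f$, we also have $\|f^\sharp\|_{L^q}\le C2^j\|f\|_{L^q}$ for $q=1,2$. Define on $\Gamma$
\[
H_1=\theta\int_J\sum_{j\le n}\tilde g_j^\sharp(t,X_t)\,dt,\qquad H_2=\theta\int_J\sum_{j\le\min\{l,n\}}g_j^\sharp(t,X_t)\,dt .
\]
Let $H_3$ be given by Cor.~\ref{pointwise} on $J$ for $\sum_{l<j\le n}g_j$, with $H_3=0$ if $l\ge n$.

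We have $\|H_2\|_{L^2}\le C\theta^{3/2}\sum_{j\le\min\{l,n\}}2^j\|g_j\|_{L^2}$ and $\sum_{j\le l}2^j\le2/\theta$. So \eqref{split} gives
\[
\|H_1\|_{L^1}\le C\theta\Lambda^{1-p}\mathcal M(J),\qquad\|H_2\|_{L^2}^2+\|H_3\|_{L^2}^2\le C\theta^2\Lambda^{2-p}\mathcal M(J).
\]
Put $H=H_1+H_2+H_3$ and $E_J=\{a\in\Gamma:\ H(a)>\lambda_J/16\}$. Chebyshev's inequality gives $\mu(E_J)\le C\Lambda^{-p}\mathcal M(J)$, which is the first part of \eqref{EJ}. The measures of the sets $E_{J'}$ play no role in this bound, so $C$ does not grow along the induction.

Let $a,b\in\Gamma\setminus E_J$ and let $\Delta$ be the left side of \eqref{straight}. Then $\sup_J|\xi_t|\le\theta(D_\theta(s)+\Delta)$. Using \eqref{defect} and the three bounds on the increments of the force, we get
\[
\Delta\le2\big(H(a)+H(b)\big)\big(D_\theta(s)+\Delta\big)+4c_0\delta2^{-n/4}\le\frac{\lambda_J}4\big(D_\theta(s)+\Delta\big)+\frac{\lambda_J}4\,\delta .
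\]
Hence $\Delta\le\lambda_JD_\theta(s)$, which is the second part of \eqref{EJ}.
\end{proof}

\subsection{Conclusion}

Define $\NN=\sum1_{B_I}$, where the sum runs over all dyadic intervals of length at most $\tau$. By Lemma~\ref{good} and the additivity of $\mathcal M$,
\[
\int_\Omega\NN\,d\mu\le C\sum_{k\ge0}(2^{-k}\tau)^p\mathcal M([0,1])\le C\tau^p\mathcal M([0,1]).
\]
Fix $a,b$ with $\NN(a)+\NN(b)<\infty$. Call a dyadic interval $I$ bad if $a$ or $b$ belongs to $B_I$. For $I=[s,s+\theta]$ with $\theta\le\tau$, let $n_I$ be the number of bad dyadic intervals contained in $I$, including $I$ itself. We show by induction on $n_I$ that
\begin{equation}\label{growth}
D_\theta(s+\theta)\le3\cdot6^{n_I}D_\theta(s).
\end{equation}
If $I$ is not bad, \eqref{straight} gives $D_\theta(s+\theta)\le(2+\lambda_0)D_\theta(s)$. If $I$ is bad, its two halves $I',I''$ satisfy $n_{I'}+n_{I''}=n_I-1$. Since $D_\theta\le D_{\theta/2}\le2D_\theta$, we then obtain
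\[
D_\theta(s+\theta)\le2\cdot(3\cdot6^{n_{I'}})(3\cdot6^{n_{I''}})\,D_\theta(s)=3\cdot6^{n_I}D_\theta(s).
\]
Finally we multiply the inequalities \eqref{growth} over the dyadic intervals of length $\tau$ between two times of $\tau\ZZ$. The corresponding numbers $n_I$ add up to at most $\NN(a)+\NN(b)$. This proves Prop.~\ref{key}.\qed

\end{document}
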